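\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ex}{ex}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\tor}{\mathrm{tors}}

\title[Linear bounds for prime power torsion]{Linear bounds for prime power torsion and low degree points on $X_0(\ell^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

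\begin{document}

\begin{abstract}
Let $\ell\leq 13$ be a prime. We prove that the $\ell$-primary torsion subgroup of an elliptic curve over a number field of degree $d$ has order at most $2880\,\ell(\ell-1)^2d$. The linear growth in $d$ is optimal, whereas the bounds in the theorems of Merel and Parent are exponential. We also show that a non-CM point on $X_0(\ell^n)$ whose degree is small compared with $\ell^n$ is the pullback of a closed point fixed by an Atkin--Lehner involution. This bounds cyclic $\ell$-power isogenies of non-CM elliptic curves by $O(d^2)$, and by the optimal $O(d)$ when $d$ is odd.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth, projective, geometrically integral curve $X/\Q$, let $\min\delta(X)$ be the least $d$ such that $X$ has infinitely many closed points of degree $d$. A closed point of smaller degree is called \textit{sporadic}. In this paper, points on modular curves are non-cuspidal unless we say otherwise.

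By results of Frey \cite{Frey} and Abramovich \cite{Abr}, $\min\delta(X_0(N))$ and $\min\delta(X_1(N))$ agree up to absolute constants with the indices of $\Gamma_0(N)$ and $\Gamma_1(N)$. Derickx and Najman \cite{DN}, completing work of Clark, Genao, Pollack and Saia \cite{CGPS}, determined the $N$ for which $X_0(N)$ has a sporadic point. Because of elliptic curves with complex multiplication (CM), all large $N$ qualify. This leaves the questions of how far below $\min\delta$ the degree of a point can lie, and which points lie far below it.

For $X_1(N)$, the first question asks for the true size of the bound in Merel's uniform boundedness theorem \cite{Merel}. Hindry and Silverman \cite{HS} asked whether $\#E(K)_\tor\ll d\log\log d$ for all elliptic curves $E$ over number fields $K$ of degree $d\geq 3$, as is the case for CM curves. For the $\ell$-primary part, CM curves suggest a bound that is linear in $d$. The bound available in the literature, due to Parent \cite{Parent}, is exponential in $d$, even for $\ell=2$.

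Our first main result gives the linear bound for the first six primes. Throughout, we put
$$c_\ell\coloneqq 2880\,\ell(\ell-1)^2.$$

\begin{theorem}\label{thm:torsion}
Let $\ell\leq 13$ be a prime and let $E$ be an elliptic curve over a number field $K$ of degree $d$. Then
$$\#E(K)[\ell^\infty]\leq c_\ell\, d.$$
\end{theorem}

This is optimal up to the constant. Indeed, if $E/\Q$ has CM by the ring of integers of a field in which $\ell=\mathfrak l\bar{\mathfrak l}$ splits, then a generator of $E[\mathfrak l^n]$ has order $\ell^n$ and degree at most $2\varphi(\ell^n)$. Such a curve exists for each $\ell\leq13$. So the least degree of a point on $X_1(\ell^n)$ lies between $\ell^n/c_\ell$ and $2\varphi(\ell^n)$.

Our second main result describes the non-CM points of $X_0(\ell^n)$ that are sporadic by a large margin. We write $w$ for the Atkin--Lehner involution at any level $\ell^r$.

\begin{theorem}\label{thm:isogeny}
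Let $\ell\leq 13$ be a prime and let $x$ be a non-CM closed point of degree $d$ on $X_0(\ell^n)$.
\begin{itemize}
\item[(1)] Suppose that $\ell^n>c_\ell\, d$. Then, after replacing $x$ by $w(x)$ if necessary, there is an $r$ with $1\leq r\leq n$ such that the closed point $z$ of $X_0(\ell^r)$ below $x$ satisfies $w(z)=z$ and $d=\ell^{n-r}\deg z$.
\item[(2)] If $d$ is odd, then $\ell^n\leq c_\ell\, d$.
\item[(3)] In all cases, $\ell^n\leq c_\ell^2\,d^2$.
\end{itemize}
\end{theorem}

Part (2) is again optimal up to the constant, since a curve of genus $g\geq1$ with a rational point has infinitely many points of every degree $\geq 2g$. It says that a point of odd degree on $X_0(\ell^n)$ either has CM or has degree at least a fixed fraction of $\min\delta(X_0(\ell^n))$.

Both theorems rest on the following non-vanishing result. It matters that it holds for every newform, and not only for most of them.

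\begin{theorem}\label{thm:rank}
Let $\ell\leq 13$ be a prime, let $n\geq 2$, and let $f$ be a newform of weight $2$ for $\Gamma_0(\ell^n)$. Then $\ord_{s=1}L(f,s)\leq 1$.
\end{theorem}

The restriction $\ell\leq 13$ enters only through Theorem~\ref{thm:rank}. We do not prove linear bounds for larger primes, or for the whole torsion subgroup; see Remark~\ref{rem:other}.

We prove Theorem~\ref{thm:rank} in Section~\ref{sec:rank}. The $\ell$-adic logarithm of a Heegner point is a value of an $\ell$-adic modular function whose reduction depends only on $f$ modulo $\ell$. There are only finitely many such reductions as $n$ varies, so a finite check shows that the logarithm is always a unit. This use of congruences follows Kriz and Li \cite{KrizLi}. The check is recorded in Table~\ref{tab:values}; it is the only numerical computation in the paper and was done by hand.

In Section~\ref{sec:X0} we prove Theorem~\ref{thm:isogeny}. Theorem~\ref{thm:rank} provides a correspondence, of degree independent of $n$, that annihilates $J_0(\ell^n)(\Q)$. Applied to a point of low degree, it gives a principal divisor that is too small to be nonzero. This way of playing a Hecke operator against the gonality is taken from Derickx, Kamienny, Stein and Stoll \cite{DKSS}. We solve the resulting identity of divisors on the $\ell$-isogeny tree, using a Galois fixed point as Elkies does in \cite{Elkies}. The points in Theorem~\ref{thm:isogeny}\,(1) survive this argument. In Section~\ref{sec:torsion} we use the transfer of the isogeny character to show that they cannot carry large torsion, which proves Theorem~\ref{thm:torsion}.

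\section{Previous work}\label{sec:previous}

Manin \cite{Manin} proved that $\#E(K)[\ell^\infty]$ is bounded in terms of $\ell$ and $K$. Bounds in terms of $\ell$ and $d$, for torsion and for isogenies of non-CM curves, follow from \cite{Frey, Abr}, and were generalized by Cadoret and Tamagawa \cite{CT}. These use Faltings' theorem and give no rate of growth in $d$. Extending Merel's method, Parent \cite{Parent} showed that a point of order $\ell^n$ in degree $d$ satisfies
$$\ell^n\leq 129(5^d-1)(3d)^6.$$
Yap \cite{Yap} recently gave a new proof of Merel's theorem for points of prime order. Polynomial bounds are known for special classes of curves, such as those with everywhere good reduction \cite{HS}, those with CM \cite{CP}, and those with rational $j$-invariant (see \cite{Bourdon} and the references therein).

For CM curves, Theorem~\ref{thm:torsion} is a consequence of known results, as we now recall.

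\begin{lemma}\label{lem:CM}
If $E$ is a CM elliptic curve over a number field $K$ of degree $d$, then $\#E(K)[\ell^\infty]\leq 24d$ for every prime $\ell$.
\end{lemma}
\begin{proof}
Let $\OO$ be the endomorphism ring of $E_{\Qbar}$, let $k$ be its fraction field, and let $M=E(Kk)[\ell^\infty]$. Choose $t$ with $M\subseteq E[\ell^t]\simeq\OO/\ell^t$. Then $M$ is an $\OO$-submodule. If $\mathfrak a$ is its annihilator, then $\#M=\#(\OO/\mathfrak a)$, because $\OO/\ell^t$ is Gorenstein. By \cite[Corollary 1.5]{BC}, the Galois group of $Kk$ acts on $E[\ell^t]$ through a subgroup of $(\OO/\ell^t)^\times$ of index at most $\#\OO^\times\cdot[Kk:k(j(E))]\leq 6d$. This subgroup is trivial modulo $\mathfrak a$, so
$$6d\geq\#(\OO/\mathfrak a)^\times\geq(1-1/\ell)^2\,\#M\geq \#M/4.\qedhere$$
\end{proof}

\section{Tools}\label{sec:tools}

We write $G_L$ for the absolute Galois group of a number field $L\subset\Qbar$, and $\chi$ for the $\ell$-adic cyclotomic character. A newform $f$ of weight $2$ for $\Gamma_0(N)$ is \textit{even} if $f|w_N=-f$, that is, if its root number is $+1$. We denote by $A_f$ the attached quotient of $J_0(N)$.

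\begin{theorem}\label{thm:GZK}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$.
\begin{itemize}
\item[(1)] \textup{(Gross--Zagier \cite{GZ})} Let $k$ be an imaginary quadratic field of odd discriminant and class number one in which all primes dividing $N$ split, and let $y\in X_0(N)(k)$ be a Heegner point. If $[y-\infty]$ has infinite order in $A_f(k)$, then $L(f/k,s)$ has a simple zero at $s=1$. In particular, $\ord_{s=1}L(f,s)\leq 1$.
\item[(2)] \textup{(Kolyvagin--Logachev \cite{KL})} If $L(f,1)\neq 0$, then $A_f(\Q)$ is finite.
\end{itemize}
\end{theorem}

We will need \textit{Ogg's bound} \cite{Ogg} (see also \cite{Poonen}). For a prime $p\neq\ell$, the curve $X_0(\ell^r)$ has more than $(p-1)\ell^r/12$ points over $\F_{p^2}$, and so its $\Q$-gonality exceeds $(p-1)\ell^r/(12(p^2+1))$. Taking $p=2$ or $p=3$ gives
\begin{equation}\label{eq:ogg}
\gon_\Q X_0(\ell^r)>\ell^r/60.
\end{equation}

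\begin{remark}\label{rem:ES}
For an odd prime $p\nmid N$, the operator $T_p-p-1$ kills $J_0(N)(\Q)_\tor$. Indeed, this group injects into $J_0(N)(\F_p)$, on which $T_p=1+p$ by the Eichler--Shimura relation.
\end{remark}

\subsection{Isogeny trees}\label{sec:trees}
Form the graph whose vertices are the non-CM $j$-invariants in $\Qbar$, two of them being joined if the curves are $\ell$-isogenous. Since the homomorphisms between two isogenous non-CM curves form an infinite cyclic group, every component is an $(\ell+1)$-regular tree. The group $G_\Q$ acts on this graph with finite orbits.

By a \textit{path} we mean an oriented path without backtracking. Sending $(E,C)$ to the sequence $j(E/C[\ell^i])$, $0\leq i\leq r$, identifies the non-CM points of $X_0(\ell^r)(\Qbar)$ with the paths of length $r$, compatibly with $G_\Q$. So a path $y$ has a field of definition $\Q(y)$ and a degree $\deg y$. The involution $w$ sends $y$ to the reversed path $\bar y$. The two degeneracy maps $\alpha,\beta\colon X_0(\ell^r)\to X_0(\ell^{r-1})$ delete the last and the first edge, respectively. A path of positive length can be extended by one edge at a given end in $\ell$ ways, so such an extension multiplies the degree by an integer between $1$ and $\ell$.

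We call a path $y$ of positive length \textit{symmetric} if $\sigma y=\bar y$ for some $\sigma\in G_\Q$. Such a $\sigma$ induces an automorphism of order $2$ of $\Q(y)=\Q(\bar y)$, so a symmetric path has even degree.

For each tree $\TT$, the stabilizer of $\TT$ in $G_\Q$ preserves a finite subtree and hence fixes its center. We choose such a fixed point $o$, which is a vertex or the midpoint of an edge. The \textit{pivot} of a path $x$ in $\TT$ is the point of $x$ nearest to $o$.

\begin{lemma}\label{lem:pivot}
The midpoint of a symmetric subpath of $x$ is the pivot of $x$.
\end{lemma}
\begin{proof}
If $\sigma$ reverses the subpath $y$, then it preserves $\TT$ and so fixes $o$. It therefore fixes the point of $y$ nearest to $o$, which must then be the midpoint of $y$. This point is interior to $y$, so it is also the point of $x$ nearest to $o$.
\end{proof}

\subsection{Isogeny characters}\label{sec:characters}
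Let $y$ be a path of length $r\geq1$. Choose a model $(E,C)$ of $y$ over $\Q(y)$, let $\lambda$ be the character by which $G_{\Q(y)}$ acts on $C$, and put
$$\varrho_y\coloneqq\lambda^2\chi^{-1}\colon G_{\Q(y)}\to(\Z/\ell^r\Z)^\times.$$
The model is unique up to quadratic twist, so $\varrho_y$ depends only on $y$. If $y'$ is a subpath of length $r'\geq 1$, then its kernel is a subquotient of $C$, and so
\begin{equation}\label{eq:sub}
\varrho_y\equiv\varrho_{y'}\pmod{\ell^{r'}}\quad\text{on }G_{\Q(y)}.
\end{equation}
By the Weil pairing, the dual isogeny has character $\chi\lambda^{-1}$, so $\varrho_{\bar y}=\varrho_y^{-1}$. Hence, if $\sigma y=\bar y$, then
\begin{equation}\label{eq:flip}
\varrho_y(\sigma g\sigma^{-1})=\varrho_y(g)^{-1}\quad\text{for all }g\in G_{\Q(y)}.
\end{equation}

\section{Newforms of level $\ell^n$}\label{sec:rank}

In this section $f=\sum a_mq^m$ is a normalized newform of weight $2$ for $\Gamma_0(\ell^n)$ with $n\geq 2$. Then $a_m=0$ whenever $\ell\mid m$. We fix an embedding $\Qbar\subset\Qbar_\ell$, and congruences between $q$-expansions are modulo the maximal ideal of $\overline\Z_\ell$.

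\subsection{The logarithm on the ordinary locus}
Let $\UU$ be the affinoid obtained from the $\ell$-adic $j$-line $X(1)$ by removing the supersingular residue discs. The connected part of $E[\ell^n]$ defines a rigid analytic map
$$\iota\colon\UU\to X_0(\ell^n),\qquad E\mapsto(E,E[\ell^n]^0),$$
which sends the cusp to $\infty$ and preserves $q$-expansions \cite{Katz}. Let $\omega_f=f\,dq/q$, and let $\log_f\colon J_0(\ell^n)(\Qbar_\ell)\to\Qbar_\ell$ be the logarithm attached to $\omega_f$. It is a homomorphism that factors through $A_f$. Put
$$F\coloneqq\sum_{\ell\nmid m}\frac{a_m}{m}\,q^m.$$
Formulas like the next one underlie \cite{BDP, LZZ, KrizLi}. We include a proof for our situation.

\begin{proposition}\label{prop:log}
The series $F$ is the $q$-expansion of a rigid analytic function on $\UU$ with $|F|\leq1$. For every $E/\Qbar_\ell$ with good ordinary reduction,
$$\log_f[\iota(E)-\infty]=F(E).$$
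\end{proposition}
\begin{proof}
By \cite[Th\'eor\`eme 5.4]{Serre76}, $f$ is an $\ell$-adic modular form of level one and weight $2$. Let $\theta=q\,d/dq$. Then $F=\lim_t\theta^{\varphi(\ell^t)-1}f$ is an $\ell$-adic modular form of weight $0$ with integral coefficients \cite[Th\'eor\`eme 5]{Serre73}. Such forms are the rigid functions on $\UU$ bounded by $1$ (see \cite[\S4.5]{Katz} and \cite[\S5]{Serre76}). We have $dF=\iota^*\omega_f$, as the two sides have the same $q$-expansion.

On any open disc, the abelian integral of a differential is an analytic primitive of it \cite[\S3]{KRZB}. So the function $H(E)\coloneqq\log_f[\iota(E)-\infty]-F(E)$ is constant on each residue disc of $\UU$.

Let $E$ have good ordinary reduction, and let $E_1,\dots,E_\ell$ be its quotients by the subgroups of order $\ell$ other than $E[\ell]^0$. The correspondence $U_\ell$ sends $\iota(E)$ to $\sum_i\iota(E_i)$ and $\infty$ to $\ell\cdot\infty$, and it kills $\omega_f$ because $a_\ell=0$. Hence $\sum_i\log_f[\iota(E_i)-\infty]=0$. Also, $E\mapsto\sum_iF(E_i)$ is a rigid function on $\UU$ with $q$-expansion $\sum_{\zeta^\ell=1}F(\zeta q^{1/\ell})=0$. Thus $\sum_iH(E_i)=0$.

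Each dual isogeny $E_i\to E$ reduces to Frobenius. So all the $E_i$ lie in the same residue disc, namely that of the $\ell$-th root of the reduction of $j(E)$, and $H$ vanishes on this disc. Every non-cuspidal residue disc of $\UU$ arises in this way.
\end{proof}

The reduction $\overline F$ is a regular function on the ordinary locus of $X(1)$ over $\overline\F_\ell$, and it is determined by its $q$-expansion. We will evaluate it at the following CM $j$-invariants $j_D$ of class number one:
$$j_{-3}=0,\quad j_{-7}=-15^3,\quad j_{-11}=-32^3,\quad j_{-19}=-96^3,\quad j_{-43}=-960^3.$$

\begin{corollary}\label{cor:criterion}
If, for one of these $D$, the prime $\ell$ splits in $\Q(\sqrt D)$ and $\overline F(j_D)\neq0$, then $\ord_{s=1}L(f,s)\leq1$.
\end{corollary}
\begin{proof}
A curve $E$ with invariant $j_D$ is ordinary at $\ell$, and $E[\ell^n]^0=E[\mathfrak l^n]$ for the prime $\mathfrak l\mid\ell$ given by our embedding. So $\iota(E)$ is a Heegner point. By Proposition~\ref{prop:log}, $\log_f[\iota(E)-\infty]$ is a unit, and so $[\iota(E)-\infty]$ has infinite order in $A_f$. Now apply Theorem~\ref{thm:GZK}\,(1).
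\end{proof}

\subsection{The primes $2$ and $3$}
\begin{proof}[Proof of Theorem~\ref{thm:rank} for $\ell\leq3$]
By theorems of Tate and Serre (see \cite{Tate}), a two-dimensional mod $\ell$ representation of $G_\Q$ unramified outside $\ell$ is reducible. Hence $a_m\equiv\sigma_1(m)$ for $\ell\nmid m$. Since $m^{-1}\equiv m$ for such $m$, and Ramanujan's function satisfies $\tau(m)\equiv m\sigma_1(m)\pmod 6$, we get $F\equiv\Delta$. As $E_4\equiv1$, this means that $\overline F=1/j$. So Corollary~\ref{cor:criterion} applies, with $D=-7$ for $\ell=2$ and $D=-11$ for $\ell=3$.
\end{proof}

\subsection{The primes $5$, $7$, $11$ and $13$}
Write $P,Q,R$ for the Eisenstein series $E_2,E_4,E_6$ with constant term $1$.

\begin{lemma}\label{lem:systems}
Let $5\leq\ell\leq13$. Then $F$ is congruent to a nonzero multiple of $\theta^tg$, where $g$ has weight $k$, $1\leq t\leq\ell-1$, $k+2t\equiv0\pmod{\ell-1}$, and
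$$g=P\ \text{ if }\ell=5,\qquad g\in\{P,Q\}\ \text{ if }\ell=7,\qquad g\in\{P,Q,R,\Delta\}\ \text{ if }\ell=11,13.$$
\end{lemma}
\begin{proof}
The reduction of $f$ is a mod $\ell$ eigenform of level one. Up to a twist by a power of $\theta$, its eigenvalues away from $\ell$ occur in some weight $\leq\ell+1$ \cite[Theorem 3.4]{Edixhoven}. The only normalized cusp form of level one and weight $\leq14$ is $\Delta$. So there is an $i$ such that, for all $m$ prime to $\ell$, either $a_m\equiv m^i\sigma_{k-1}(m)$ with $k$ even, or $\ell\geq 11$ and $a_m\equiv m^i\tau(m)$, in which case we put $k=12$.

In the first case, exponents matter only modulo $\ell-1$ and $\sigma_{k-1}(m)=m^{k-1}\sigma_{1-k}(m)$, so we may assume that $1\leq k-1\leq(\ell-1)/2$. The normalizing constants $-24$, $240$, $-504$ of $P,Q,R$ are units whenever these series occur. In both cases, comparing the determinants of the attached Galois representations gives $k+2i\equiv2\pmod{\ell-1}$. Take $t\equiv i-1\pmod{\ell-1}$.
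\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank} for $5\leq\ell\leq13$]
By Ramanujan's identities
$$12\,\theta P=P^2-Q,\qquad3\,\theta Q=PQ-R,\qquad2\,\theta R=PR-Q^2,\qquad\theta\Delta=P\Delta,$$
the series $\theta^tg$ is an isobaric polynomial of weight $k+2t$ in $P,Q,R$. Recall that $E_{\ell-1}\equiv1$ and $P\equiv E_{\ell+1}/E_{\ell-1}$. For $\ell=5,7,11,13$, the last quotient is
\begin{equation}\label{eq:P}
R/Q,\qquad Q^2/R,\qquad E_{12}/(QR),\qquad Q^2R/E_{12},
\end{equation}
respectively, where $691E_{12}=441Q^3+250R^2$. So, up to a nonzero constant, $\overline F$ is obtained by substituting \eqref{eq:P} for $P$ in the polynomial $\theta^tg$ and dividing by a power of $E_{\ell-1}$.

Choose $Q_0,R_0\in\F_\ell$ with $1728Q_0^3/(Q_0^3-R_0^2)=j_D$, and define $P_0$ by \eqref{eq:P}. For $t<\ell$, let $g_t\in\F_\ell$ be the value of the polynomial $\theta^tg/t!$ at $(P_0,Q_0,R_0)$. Then $\overline F(j_D)\neq0$ if and only if $g_t\neq0$. By the Leibniz rule,
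\begin{align*}
12(t+1)P_{t+1}&=\sum P_iP_{t-i}-Q_t, & 3(t+1)Q_{t+1}&=\sum P_iQ_{t-i}-R_t,\\
2(t+1)R_{t+1}&=\sum (P_iR_{t-i}-Q_iQ_{t-i}), & (t+1)\Delta_{t+1}&=\sum P_i\Delta_{t-i},
\end{align*}
where the sums run over $0\leq i\leq t$. These recursions give Table~\ref{tab:values}.

\begin{table}[H]
\centering
\begin{tabular}{c|c|c|l}
$\ell$ & $D$ & $(P_0,Q_0,R_0)$ & Values in $\F_\ell$\\
\hline
$5$ & $-19$ & $(2,1,2)$ & $P_1=4,\ P_3=2$\\
\hline
$7$ & $-3$ & $(0,0,1)$ & $P_2=4,\ P_5=5,\ Q_1=2,\ Q_4=3$\\
\hline
$11$ & $-7$ & $(3,6,3)$ & $P_4=2,\ P_9=7,\ Q_3=7,\ Q_8=9,$\\
 & & & $R_2=6,\ R_7=9,\ \Delta_4=3\Delta_0,\ \Delta_9=3\Delta_0$\\
\hline
$13$ & $-3$ & $(0,0,1)$ & $P_5=11,\ Q_4=7,\ Q_{10}=5,$\\
 & & & $R_3=2,\ R_9=7,\ \Delta_6=10\Delta_0,\ \Delta_{12}=6\Delta_0$\\
\hline
$13$ & $-43$ & $(10,6,3)$ & $P_{11}=5$
\end{tabular}
\caption{The values $g_t$ for the pairs $(g,t)$ of Lemma~\ref{lem:systems}.}
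\label{tab:values}
\end{table}

In each row, $\ell$ splits in $\Q(\sqrt D)$ and $\Delta_0\neq0$. Every pair $(g,t)$ of Lemma~\ref{lem:systems} appears with a nonzero value. (A second field is needed for $\ell=13$ because $P_{11}=0$ when $D=-3$.) The theorem follows from Corollary~\ref{cor:criterion}.
\end{proof}

Combining Theorem~\ref{thm:rank} with Theorem~\ref{thm:GZK}\,(2), we obtain the following.

\begin{corollary}\label{cor:finite}
If $\ell\leq13$ and $f$ is an even newform of level $\ell^n$ with $n\geq2$, then $A_f(\Q)$ is finite.
\end{corollary}

\section{Low degree points on $X_0(\ell^n)$}\label{sec:X0}

From now on $\ell\leq13$. We put $\kappa\coloneqq2880(\ell-1)^2$, so that $c_\ell=\ell\kappa$. Define the \textit{excess} of a path $y$ by
$$\ex(y)\coloneqq\ell^{\len y}/\deg y.$$
Since $\kappa>\ell^2$, a path of excess greater than $\kappa$ has length at least $3$.

\subsection{An identity of divisors}
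Let $y$ be a path of length $r\geq3$, and let $y^\circ$ be $y$ without its first and last edges. The paths $u$ with $u^\circ=y^\circ$ form an $\ell\times\ell$ \textit{grid}, whose rows are indexed by the first edge and whose columns are indexed by the last edge. Let $S$ and $S'$ be the sets of Galois conjugates of $y$ and of $\bar y$ that lie in this grid. They are equal or disjoint, and both are stable under $G_{\Q(y^\circ)}$. The set $S'$ is nonempty if and only if $y^\circ$ is symmetric.

\begin{proposition}\label{prop:grid}
If $\ex(y)>\kappa$, then the function $\mathbf 1_S-\mathbf 1_{S'}$ on the grid is the sum of a function of the row and a function of the column.
\end{proposition}
\begin{proof}
Consider the correspondences $A=\alpha^*\alpha_*$ and $B=\beta^*\beta_*$ on $X_0(\ell^r)$. They send a path to the sum of its row and the sum of its column, respectively. In particular they commute, and $wAw=B$. Put
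$$\Theta\coloneqq(\ell-A)(\ell-B)(1-w).$$
The old subspace of $S_2(\Gamma_0(\ell^r))$ is the sum of the images of $\alpha^*$ and $\beta^*$, which are killed by $\ell-A$ and $\ell-B$, respectively. On newforms, $A$ and $B$ vanish. So the image of $\Theta$ on differentials is spanned by the even newforms of level $\ell^r$. By Corollary~\ref{cor:finite}, the abelian variety $\Theta(J_0(\ell^r))$ has only finitely many rational points. The divisor $\Theta(\infty)$ is cuspidal of degree $0$, so its class is torsion by the Manin--Drinfeld theorem. Hence $\Theta$ sends every $\Q$-rational divisor to a divisor whose class lies in $J_0(\ell^r)(\Q)_\tor$.

Let $Y$ be the sum of the conjugates of $y$, and choose $p\in\{3,5\}$ different from $\ell$. By Remark~\ref{rem:ES}, the divisor $Z\coloneqq(T_p-p-1)\Theta Y$ is principal. The absolute values of its coefficients add up to at most
$$2(p+1)\cdot\bigl(2(\ell-1)\bigr)^2\cdot2\deg y\leq96(\ell-1)^2\deg y.$$
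If $Z\neq0$, it is therefore the divisor of a nonconstant function over $\Q$ of degree at most $48(\ell-1)^2\deg y<\ell^r/60$, contradicting \eqref{eq:ogg}. So $Z=0$.

This says that each coefficient of $\Theta Y$ is the average of the coefficients at the $p+1$ neighboring points under $T_p$. The support of $\Theta Y$ is a finite set of non-CM points, and each of them has an infinite orbit under $T_p$. By the maximum principle, $\Theta Y=0$.

The operators $A$ and $B$ preserve each grid, and the part of $(1-w)Y$ in the grid of $y$ is $\phi=\mathbf 1_S-\mathbf 1_{S'}$. So $(\ell-A)(\ell-B)\phi=0$, that is, $\ell^2\phi=A(\ell\phi-B\phi)+\ell B\phi$. The first summand depends only on the row, and the second only on the column.
\end{proof}

\subsection{Paths of large excess}
Let $x=(v_0,\dots,v_n)$ be a path, and let $c\in\frac12\Z$, $0\leq c\leq n$, be the position of its pivot. Write $x[a,b]=(v_a,\dots,v_b)$. For $b-a\geq2$, we say that $x[a,b]$ is \textit{right free} if $\deg x[a,b]=\ell\deg x[a,b-1]$, and \textit{left free} if $\deg x[a,b]=\ell\deg x[a+1,b]$. Deleting an edge at a free end does not change the excess. Deleting an edge at any end divides the excess by at most $\ell$.

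\begin{lemma}\label{lem:free}
Suppose that $\ex(x[a,b])>\kappa$. If $a+b>2c$, then $x[a,b]$ is right free. If $a+b<2c$, then it is left free.
\end{lemma}
\begin{proof}
By reversing $x$, it suffices to prove the first statement. Let $y=x[a,b]$ be a counterexample of minimal length. By Lemma~\ref{lem:pivot}, $y^\circ$ is not symmetric, so $S'=\emptyset$. By Proposition~\ref{prop:grid}, $\mathbf 1_S$ is a function of the row plus a function of the column. If neither were constant, their sum would take at least three values. Hence $S$ is a union of rows or a union of columns, and so $y$ is right free or left free.

By assumption it must be left free. Then $x[a+1,b]$ has the same excess as $y$, so it is right free by minimality. Thus $\deg y=\ell^2\deg y^\circ$. Since $\deg x[a,b-1]\leq\ell\deg y^\circ$, this forces $y$ to be right free, a contradiction.
\end{proof}

\begin{proposition}\label{prop:structure}
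Let $x$ be a path with $\ex(x)>c_\ell$, and let $z$ be the longest subpath of $x$ whose midpoint is the pivot of $x$. Then $\ex(z)=\ex(x)$, and $z$ is symmetric.
\end{proposition}
\begin{proof}
After reversing $x$ we may assume that $c\leq n/2$, so $z=x[0,2c]$. Applying Lemma~\ref{lem:free} to $x[0,b]$ for $b=n,n-1,\dots,2c+1$ gives $\ex(z)=\ex(x)$.

We claim that every $y=x[a,b]$ with $a+b=2c$ and $\ex(y)>c_\ell$ is symmetric. Let $y$ be a counterexample of minimal length, so that $S\cap S'=\emptyset$. Both $x[a+1,b]$ and $x[a,b-1]$ have excess greater than $\kappa$. By Lemma~\ref{lem:free}, the first is right free and the second is left free. So $G_{\Q(y^\circ)}$ acts transitively on the columns of the grid, and also on the rows. Hence $\mathbf 1_S-\mathbf 1_{S'}$ has constant column sums and constant row sums, and by Proposition~\ref{prop:grid} it is constant.

Its value at $y$ is $1$, so $S$ is the whole grid and $S'=\emptyset$. Thus $\ex(y^\circ)=\ex(y)$ and $y^\circ$ is not symmetric, contradicting minimality.
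\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isogeny}]
Choose a geometric point above the closed point, and view it as a path $x$. After applying $w$ we may assume that $c\leq n/2$. Part (1) is Proposition~\ref{prop:structure}, with $r=2c$. Part (2) follows, as symmetric paths have even degree.

For (3), let $a=\lceil c\rceil\leq(n+1)/2$. If $\ex(x[a,n])>\kappa$, then repeated use of Lemma~\ref{lem:free} gives $\ex(x[a,a+2])>\kappa$, which is impossible. So $\ell^{(n-1)/2}\leq\ell^{n-a}\leq\kappa d$, and $\ell^n\leq\ell\kappa^2d^2\leq c_\ell^2d^2$.
\end{proof}

\begin{remark}
We do not know whether points as in Theorem~\ref{thm:isogeny}\,(1) exist. A non-CM point of degree $e$ on the curve $X_{\mathrm{ns}}^+(\ell^k)$, attached to the normalizer of a non-split Cartan subgroup, gives a point of degree at most $2e(\ell+1)\ell^{k-1}$ on $X_0(\ell^{2k})$. So excluding them would bound from below the degrees of non-CM points on $X_{\mathrm{ns}}^+(\ell^k)$, where no quotient of rank zero is available.
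\end{remark}

\section{Bounding the torsion}\label{sec:torsion}

For a finite extension $L'/L$ and a character $\psi$ of $G_{L'}$, let $N_{L'/L}\psi$ be the character of $G_L$ obtained by composing $\psi$ with the transfer. This operation is transitive in towers and commutes with reduction of the values. If $\psi$ is the restriction of a character of $G_L$, then $N_{L'/L}\psi=\psi^{[L':L]}$.

\begin{lemma}\label{lem:transfer}
Let $x$ and $z$ be as in Proposition~\ref{prop:structure}, and let $L=\Q(z)$. Let $K\supseteq\Q(x)$ be a number field, and let $\nu<\len x$ be an integer such that $\varrho_x\equiv\chi^{-1}\pmod{\ell^\nu}$ on $G_K$. Then
$$\chi^{2[K:L]}\equiv1\pmod{\ell^\nu}\quad\text{on }G_L.$$
\end{lemma}
\begin{proof}
Let $r=\len z\geq3$, and let $z=x_0,x_1,\dots,x_s=x$ be the paths obtained by adding one edge at a time. As $\ex(z)=\ex(x)$, each extension $\Q(x_{i+1})/\Q(x_i)$ has degree exactly $\ell$. Put
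$$\tau_i\coloneqq N_{\Q(x_i)/L}\,\varrho_{x_i}\colon G_L\to(\Z/\ell^{r+i}\Z)^\times.$$
By \eqref{eq:sub}, we have $\tau_{i+1}\equiv\tau_i^\ell\pmod{\ell^{r+i}}$.

Choose $\sigma$ with $\sigma z=\bar z$. Let $g\in G_L$, and put $h=g\cdot\sigma g\sigma^{-1}\in G_L$. By \eqref{eq:flip}, $\tau_0(h)=1$. If $u\equiv1\pmod{\ell^k}$ with $k\geq1$, then $u^\ell\equiv1\pmod{\ell^{k+1}}$. So, by induction, $\tau_i(h)\equiv1\pmod{\ell^{r+i-1}}$ for all $i$. In particular, $\tau_s(h)\equiv1\pmod{\ell^\nu}$.

On the other hand, applying $N_{K/L}$ to the hypothesis gives
$$\tau_s^{[K:\Q(x)]}\equiv\chi^{-[K:L]}\pmod{\ell^\nu}.$$
Evaluate this at $h$, and use $\chi(h)=\chi(g)^2$.
\end{proof}

Applied to the path given by a point of order $\ell^n$, this lemma already bounds the exponent of $E(K)[\ell^\infty]$. To bound the order, we apply it to a path that is well chosen in a family.

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
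By Lemma~\ref{lem:CM}, we may assume that $E$ does not have CM. Write $E(K)[\ell^\infty]=\langle P_1\rangle\oplus\langle P_2\rangle$, where $P_1$ and $P_2$ have orders $\ell^n\geq\ell^m$, and suppose that $\ell^{n+m}>c_\ell\,d$. Put
$$\mu\coloneqq\max(m-1,0),\qquad\nu\coloneqq\min(n,n+m-1),$$
so that $\mu+\nu=n+m-1$.

\smallskip
\textsc{A family of paths.} Let $E'=E/\langle\ell^mP_1\rangle$, and let $y$ be the path of length $n-m$ from $j(E)$ to $j(E')$. The images of $P_1$ and $P_2$ generate $E'[\ell^m]$, so $G_K$ acts trivially on both $E[\ell^m]$ and $E'[\ell^m]$. Let $x$ be any path obtained by attaching an arm of length $m$ to each end of $y$. Then $x$ is fixed by $G_K$, and so $\ex(x)\geq\ell^{n+m}/d>c_\ell$. The part of $x$ from $j(E)$ onwards corresponds to a cyclic subgroup of order $\ell^n$ contained in $E(K)$. By \eqref{eq:sub}, we have $\varrho_x\equiv\chi^{-1}\pmod{\ell^n}$ on $G_K$. Thus Lemma~\ref{lem:transfer} applies to $x$, $K$ and $\nu$.

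If $m\geq1$, we fix the innermost edge of each arm so that it does not lead towards $o$. This is possible because every vertex has $\ell+1\geq3$ neighbors. Then $x$ has the same pivot as $y$. We keep the arm farther from the pivot fixed (either one, in case of a tie), and let the remaining edges of the other arm vary. This gives paths $x_t$ for $1\leq t\leq\ell^\mu$. If $m=0$, there is just the one path $x_1=y$.

Let $z_t$ be the symmetric subpath of $x_t$ given by Proposition~\ref{prop:structure}, and choose $\sigma_t\in G_\Q$ that reverses it. The pivot cuts $z_t$ into two halves. One half, $H$, does not depend on $t$. The other half, $H_t$, contains the varying arm, so the $H_t$ are pairwise distinct. The element $\sigma_t$ carries $H$ to $H_t$.

\smallskip
\textsc{The degree of $\Q(z_1)$.} Let $\Q_\infty$ be the cyclotomic $\Z_\ell$-extension of $\Q$. Number the paths so that $[\Q(z_t)\cap\Q_\infty:\Q]$ is smallest for $t=1$. Write $L=\Q(z_1)$ and $\ell^b=[L\cap\Q_\infty:\Q]$. Then $L\cap\Q_\infty\subseteq\Q(z_t)$ for all $t$. Since $\sigma_t^2$ fixes $z_t$, it acts trivially on the cyclic extension $L\cap\Q_\infty$ of $\Q$. Hence $L\cap\Q_\infty$ has a subfield $L_0$ of degree at least $\ell^b/2$ that is fixed by every $\sigma_t$.

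The paths $\sigma_tz_1$ are conjugates of $z_1$ over $L_0$. They are pairwise distinct, because $\sigma_t$ carries the half $H$ of $z_1$ to $H_t$. So $[L:L_0]\geq\ell^\mu$, and
\begin{equation}\label{eq:lower1}
[L:\Q]\geq\ell^{b+\mu}/2.
\end{equation}

\smallskip
\textsc{The degree of $K$ over $\Q(z_1)$.} Let $\ell'=\ell$ if $\ell$ is odd, and $\ell'=4$ if $\ell=2$. By the definition of $b$, there is a $g\in G_L$ such that $\chi(g)$ is a root of unity times $1+\ell'\ell^b$. By Lemma~\ref{lem:transfer}, we have $(1+\ell'\ell^b)^{2[K:L]}\equiv1\pmod{\ell^\nu}$. So $\ell^\nu$ divides $2[K:L]\,\ell'\ell^b$, and
\begin{equation}\label{eq:lower2}
[K:L]\geq\ell^{\nu-b}/(4\ell).
\end{equation}

Multiplying \eqref{eq:lower1} and \eqref{eq:lower2} gives $d\geq\ell^{n+m}/(8\ell^2)$. Since $c_\ell\geq8\ell^2$, this contradicts the assumption that $\ell^{n+m}>c_\ell\,d$.
\end{proof}

\begin{remark}\label{rem:other}
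Sections~\ref{sec:X0} and~\ref{sec:torsion} use the assumption $\ell\leq13$ only through Corollary~\ref{cor:finite}, and only at levels $\ell^r>\kappa$. Enlarging $\kappa$, we see that Theorems~\ref{thm:torsion} and~\ref{thm:isogeny} hold, with some constant in place of $c_\ell$, for every prime $\ell$ such that $L(f,1)\neq0$ for all but finitely many even newforms $f$ of $\ell$-power level. We have not proved this for any $\ell>13$.
\end{remark}

\begin{thebibliography}{CGPS22}

\bibitem[Abr96]{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996), no. 20, 1005--1011.

\bibitem[BC20]{BC} A. Bourdon and P. L. Clark, \emph{Torsion points and Galois representations on CM elliptic curves}, Pacific J. Math. \textbf{305} (2020), 43--88.

\bibitem[BDP13]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013), 1033--1148.

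\bibitem[Bou26]{Bourdon} A. Bourdon, \emph{On the finiteness of isolated $j$-invariants for $X_1(N)$}, arXiv:2608.19354.

\bibitem[CGPS22]{CGPS} P. L. Clark, T. Genao, P. Pollack and F. Saia, \emph{The least degree of a CM point on a modular curve}, J. Lond. Math. Soc. \textbf{105} (2022), 825--883.

\bibitem[CP15]{CP} P. L. Clark and P. Pollack, \emph{The truth about torsion in the CM case}, C. R. Math. Acad. Sci. Paris \textbf{353} (2015), 683--688.

\bibitem[CT13]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013), 2301--2344.

\bibitem[DKSS23]{DKSS} M. Derickx, S. Kamienny, W. Stein and M. Stoll, \emph{Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory \textbf{17} (2023), 267--308.

\bibitem[DN25]{DN} M. Derickx and F. Najman, \emph{Sporadic points on $X_0(N)$}, arXiv preprint, 2025.

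\bibitem[Edi92]{Edixhoven} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992), 563--594.

\bibitem[Elk04]{Elkies} N. D. Elkies, \emph{On elliptic $K$-curves}, Modular curves and abelian varieties, Progr. Math. \textbf{224}, Birkh\"auser, 2004, 81--91.

\bibitem[Fre94]{Frey} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994), 79--83.

\bibitem[GZ86]{GZ} B. H. Gross and D. B. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem[HS99]{HS} M. Hindry and J. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 97--100.

\bibitem[Kat73]{Katz} N. M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

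\bibitem[KL90]{KL} V. A. Kolyvagin and D. Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990), 1229--1253.

\bibitem[KL19]{KrizLi} D. Kriz and C. Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma \textbf{7} (2019), e15.

\bibitem[KRZB16]{KRZB} E. Katz, J. Rabinoff and D. Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. \textbf{165} (2016), 3189--3240.

\bibitem[Man69]{Manin} Yu. I. Manin, \emph{The $p$-torsion of elliptic curves is uniformly bounded}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 459--465.

\bibitem[Mer96]{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996), 437--449.

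\bibitem[Ogg74]{Ogg} A. P. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France \textbf{102} (1974), 449--462.

\bibitem[Par99]{Parent} P. Parent, \emph{Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. Reine Angew. Math. \textbf{506} (1999), 85--116.

\bibitem[Poo07]{Poonen} B. Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. \textbf{14} (2007), 691--701.

\bibitem[Ser73]{Serre73} J.-P. Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, Lecture Notes in Math. \textbf{350}, Springer, 1973, 191--268.

\bibitem[Ser76]{Serre76} J.-P. Serre, \emph{Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. \textbf{22} (1976), 227--260.

\bibitem[Tat94]{Tate} J. Tate, \emph{The non-existence of certain Galois extensions of $\Q$ unramified outside $2$}, Contemp. Math. \textbf{174} (1994), 153--156. For $\ell=3$, see J.-P. Serre, \emph{\OE uvres}, vol. III, Springer, 1986, p. 710.

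\bibitem[Yap26]{Yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.

\end{thebibliography}
\end{document}
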